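# The critical van der Waals fluid in 3D converges to $\Phi^4_3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study particles in three dimensions interacting through a hard core, a finite-range pair potential and a Kac attraction of range $\gamma^{-1}$. We assume neither a symmetry between liquid and vapour nor any correlation inequality. Suppose that the van der Waals theory has a non-degenerate critical point at which the short-range system is mixing. We prove that, in a window of size $\gamma^6\times\gamma^9$ in temperature and chemical potential, the rescaled density converges in law to the $\Phi^4_3$ measure on a torus. We also prove that the rescaled pressure of the *infinite* system converges to the infinite-volume pressure of $\Phi^4_3$, and we locate the window.

The hypotheses hold for the lattice gas and for an array of hard rods obeying the original van der Waals equation. For hard spheres we verify the mixing hypothesis, so that only a condition on their equation of state remains.

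## 1 Introduction

Our object is a gas of classical particles in three dimensions with a hard core, a short-range potential and a weak attraction of range $\gamma^{-1}$. As $\gamma\to0$, its pressure is given by the van der Waals–Maxwell theory, whose coexistence line ends in a critical point. We examine the small neighbourhood of this point in which that theory fails. There the rescaled density converges to the $\Phi^4_3$ measure, formally
$$
\exp\Big(-\int \tfrac12|\nabla\phi|^2+\tfrac\lambda4\phi^4+\tfrac{r-\infty}2\phi^2-h\phi\Big)\,d\phi, \tag{1.1}
$$
and the equation of state of the infinite system converges to that of (1.1).

The van der Waals theory was derived in [KUH63, LP66]. Phase coexistence at fixed $\gamma$, away from the critical point, was proved for special continuum models in [LMP99, HJLP25]. The description of the liquid–vapour critical point by (1.1) goes back to [HS72], and predictions for the crossover from mean-field behaviour are found in [LBB96, PRV99].

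Rigorous results near the critical point concern spin systems. Simon and Griffiths [SG73] approximated $\Phi^4_2$ by Ising ferromagnets. Convergence of the Ising–Kac Glauber dynamics to the dynamical $\Phi^4_d$ model, conjectured in [GLP99], was proved for $d=2$ in [MW17], and for $d=3$ by Grazieschi, Matetski and Weber [GMW25], whose scaling we adopt. The Gibbs measures for $d=2$ were treated in [HI18]. These three results are on a torus and concern a symmetric model without short-range forces. For limits of continuous stochastic PDEs see [HX18, FG19, CK26], and for quantum gases see [NZZ25].

A fluid presents three further difficulties. It has no spin-flip symmetry, so terms of every degree appear, and the odd ones produce new divergences. Its short-range correlations make these terms non-local, and are uncontrolled at high density, where the fluid may freeze. Finally, the equation of state is defined in infinite volume, so all errors must be small per unit volume.

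We linearise the attraction by a Gaussian field, as in [HS72], and apply the variational method of Barashkov and Gubinelli [BG20]. The change of variables (4.9) is an adaptation of theirs, and they suggested that the method should apply to universality. We add a local density approximation which needs mixing only near the critical density. We also replace $\Gamma$-convergence by an explicit transfer of controls between models, which is uniform in the volume.

### 1.1 Structure of the article

Section 2 defines the fluid, states the main result (Theorem 2.3) and rewrites the partition function. Section 3 introduces the limit. In Section 4 we renormalise the variational problem for the free energy, and in Section 5 we remove the irrelevant terms. Section 6 compares different models, and Section 7 concludes the proof. Appendix A treats the short-range system.

### 1.2 Notation

We write $\mathbb T_L=\mathbb R^3/L\mathbb Z^3$ and $\langle k\rangle=(1+|k|^2)^{1/2}$. For random functions on $\mathbb T_L$ we set
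$$
\mathbf Ef=L^{-3}\,\mathbb E\!\int f,\quad (f,g)=\mathbf E[fg],\quad \|f\|_q=(\mathbf E|f|^q)^{1/q},\quad \|f\|_{H^s}=\|\langle\nabla\rangle^sf\|_2 .
$$
A Fourier multiplier $C$ has symbol $C(k)$, kernel $C(x)$ on $\mathbb R^3$, and periodised kernel $C^L(x)$. Its norm for every $\|\cdot\|_q$ is at most $\int|C(x)|dx$. The symbols $\lesssim$, $O$ and $o$ are always uniform in $L\ge1$.

## 2 The van der Waals fluid

Let $\mathfrak m\neq0$ be a locally finite $\mathbb Z^3$-periodic measure on $\mathbb R^3$, for instance Lebesgue measure. Let $v(x,y)$ be a symmetric pair potential, bounded below and invariant under integer translations. We assume $v=+\infty$ for $|x-y|<d_0$ and $v=0$ for $|x-y|>d_1$, where $0<d_0\le d_1$. The *reference system* on $\mathbb T_N$, $N\in\mathbb N$, with chemical potential $\psi(\cdot)$ is defined by
$$
\mathcal F_N(\psi)=\log\sum_{n\ge0}\frac1{n!}\int\exp\Big(\sum_i\psi(x_i)-\sum_{i<j}v(x_i,x_j)\Big)\,\mathfrak m^{\otimes n}(dx).
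$$
Its pressure $p(\nu)=\lim_N N^{-3}\mathcal F_N(\nu)$ is convex and Lipschitz [Rue69]. We fix $\nu_c\in\mathbb R$ and make two assumptions.

**Assumption 2.1.** There are $s_0,c>0$ with the following property. Let $Q$ be a cube of side $\ell\ge1$, and let $\psi$ be measurable with $|\psi-\nu_c|\le s_0$. Then the reference Gibbs measures in the concentric cube $2Q$, with any two boundary conditions, induce laws in $Q$ at total variation distance at most $c^{-1}e^{-c\ell}$.

By Lemma A.1, $p$ is then smooth near $\nu_c$. We put $p_n=p^{(n)}(\nu_c)$.

**Assumption 2.2.** We have $p_2>0$, $p_4<0$, and
$$
U(s):=p_0+p_1s+\tfrac12p_2s^2-p(\nu_c+s)>0\qquad\text{for all }s\ne0 .
$$

In particular $p_3=0$.

Let $\mathfrak K\ge0$ be smooth, radial and compactly supported, with $\int\mathfrak K=1$, $\int|x|^2\mathfrak K=6$ and $\widehat{\mathfrak K}\ge0$. Set $\mathfrak K_\gamma=\gamma^3\mathfrak K(\gamma\,\cdot)$. The *fluid* is the random configuration $\omega\subset\mathbb T_N$ with partition function
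$$
\Xi=\sum_{n\ge0}\frac1{n!}\int\exp\Big(\mu n-\sum_{i<j}v(x_i,x_j)+\frac a2\sum_{i,j}\mathfrak K_\gamma(x_i-x_j)\Big)\,\mathfrak m^{\otimes n}(dx).
$$
For a pure hard core, $a>0$ is the inverse temperature. We write $p_{\gamma,N}(a,\mu)=N^{-3}\log\Xi$ and $p_\gamma=\lim_Np_{\gamma,N}$.

The van der Waals pressure is $\max_\nu\,[p(\nu)-(\nu-\mu)^2/2a]$. Assumption 2.2 says that it has a non-degenerate critical point at $a_c=1/p_2$, $\mu_c=\nu_c-a_cp_1$.

### 2.1 Convergence of a rescaled model

Define
$$
\lambda=-\frac{a_c^2p_4}6,\quad g=\int\frac{\widehat{\mathfrak K}}{1-\widehat{\mathfrak K}}\frac{d\xi}{(2\pi)^3},\quad b=-\frac{a_cgp_5}{2p_4},\quad \rho_\gamma=p_1+\gamma^3bp_2 ,
$$
and the rescaled density
$$
X_\gamma(x)=\sqrt{a_c}\,\gamma^{-3}\Big(\sum_{y\in\omega}\mathfrak K_\gamma(\gamma^{-4}x-y)-\rho_\gamma\Big).
$$
The $\Phi^4_3$ measure $\mathbb Q^L_{r,h}$ on $\mathbb T_L$ with coupling $\lambda$, and its infinite-volume pressure $\mathcal P(r,h)$, are defined in Section 3.

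**Theorem 2.3.** *Let Assumptions 2.1 and 2.2 hold. For small $\gamma$ and $N\ge\gamma^{-4}$ there are constants $a_{\gamma,N},\mu_{\gamma,N},e_{\gamma,N}$, with limits $a_\gamma,\mu_\gamma,e_\gamma$ as $N\to\infty$, such that the following holds for*
$$
a=a_{\gamma,N}-a_c\gamma^6r,\qquad \mu=\mu_{\gamma,N}+a_c\rho_\gamma\gamma^6r+\sqrt{a_c}\,\gamma^9h. \tag{2.1}
$$

1. *Let $L\ge1$, $r,h\in\mathbb R$ and $\gamma=(L/N)^{1/4}$. As $N\to\infty$, the field $X_\gamma$ converges in law in $\mathscr D'(\mathbb T_L)$ to $\mathbb Q^L_{r,h}$, and its Laplace transforms converge.*

2. *Take $N=\infty$ in (2.1). Then, locally uniformly in $(r,h)\in\mathbb R^2$,*
$$
\lim_{\gamma\to0}\gamma^{-12}\Big(p_\gamma(a,\mu)-p_\gamma(a_\gamma,\mu_\gamma)-e_\gamma(a-a_\gamma)-\rho_\gamma(\mu-\mu_\gamma)\Big)=\mathcal P(r,h). \tag{2.2}
$$

3. *We have $\mu_\gamma=\nu_c-a_\gamma\rho_\gamma+b\gamma^3+O(\gamma^5)$ and, for a constant $c_*$,*
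$$
\frac{a_\gamma}{a_c}=1+3\lambda g\,\gamma^3+c_*\gamma^5-\frac{9\lambda^2}{8\pi^2}\,\gamma^6\log\frac1\gamma+O(\gamma^6). \tag{2.3}
$$

**Remark 2.4.** By convexity, (2.2) gives convergence of the isotherms:
$$
\sqrt{a_c}\,\gamma^{-3}(\partial^\pm_\mu p_\gamma-\rho_\gamma)\to\partial_h\mathcal P
$$
wherever the right-hand side exists. The limit is odd in $h$, so a symmetry between liquid and vapour emerges. Wherever $\mathcal P(r,\cdot)$ has a corner (see [CGW22] for the phase transition of $\Phi^4_3$), the density rises by order $\gamma^3$ over an interval of $\mu$ of length $o(\gamma^9)$. We do not claim that this rise is a discontinuity at fixed $\gamma$.

**Remark 2.5.** Here are three examples with a pure hard core.

* *Lattice gas.* Let $\mathfrak m$ be the counting measure on $\mathbb Z^3$ and $d_0<1$. Then $p=\log(1+e^\nu)$, both assumptions hold, and $\lambda=\frac13$, as in [GMW25].
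* *Hard rods.* Let $\mathfrak m$ be the length on $\mathbb R\times\mathbb Z^2$ and $d_0<1$. The reference system is a product of one-dimensional finite-range systems, so Assumption 2.1 holds. With $\rho=p'$ we have $p=\rho/(1-d_0\rho)$, which gives van der Waals' own equation. The function $p''=\rho(1-d_0\rho)^2$ has a unique, non-degenerate maximum. Hence Assumption 2.2 holds, with $\lambda=d_0/3$ and $p_5\ne0$.
* *Hard spheres.* Let $\mathfrak m$ be Lebesgue measure and $\mathfrak v=\frac{4\pi}3d_0^3$. Lemma A.3 verifies Assumption 2.1 for $e^{\nu_c}\mathfrak v<11$. The Carnahan–Starling approximation [CS69] satisfies Assumption 2.2 with $e^{\nu_c}\mathfrak v\approx4.1$. We do not prove this for the exact pressure, so for hard spheres the theorem is conditional on Assumption 2.2 holding in that range.

### 2.2 A functional integral for the pressure

Put $\varepsilon=\gamma^3$, $\eta=\gamma^4$ and $L=\eta N$, so that $N^3=\varepsilon^{-4}L^3$. From now on $|a-a_c|\le4\lambda ga_c\varepsilon$.

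A *vertex* is a symmetric signed measure $w$ on $(\mathbb R^3)^n$ with $\|w\|=\int(1+|y|^2)|w|(dy)<\infty$. We write $\bar w$ for its total mass, and
$$
w[\phi]=\int_{\mathbb T_L}\int\prod_i\phi(x+\eta y_i)\,w(dy)\,dx .
$$
Lemma A.1 provides vertices $\kappa_n$ with $\bar\kappa_n=p_n$, which are the cumulants of the reference system. For $\psi$ on $\mathbb T_L$, let
$$
\mathcal R(\psi)=\varepsilon^{-4}\sum_{n=1}^8\frac{\kappa_n[\psi]}{n!}-\mathcal F_N\big(\nu_c+\psi(\eta\,\cdot)\big)+\mathcal F_N(\nu_c).
$$

Let $\zeta$ be the centred Gaussian field on $\mathbb T_L$ with covariance $\varepsilon^2\widehat{\mathfrak K}(\varepsilon k)$. Then $\Xi=\mathbb E\exp\mathcal F_N(\mu+\varepsilon\sqrt a\,\zeta(\eta\,\cdot))$. We substitute
$$
\zeta=\phi+\varepsilon^{-1}\sqrt a\,\rho,\qquad \rho=(\nu_c+\varepsilon b-\mu)/a .
$$
The argument of $\mathcal F_N$ becomes $\nu_c+\varepsilon b+\varepsilon\sqrt a\,\phi$, and the Cameron–Martin formula gives the factor $\exp(-\varepsilon^{-3}\sqrt a\rho\int\phi-\frac12a\rho^2N^3)$. Under the resulting probability measure,
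$$
\phi\overset{\rm law}=\sqrt{a/a_c}\,X_\gamma+\varepsilon^{-1}\sqrt a\,(\rho_\gamma-\rho)+\zeta', \tag{2.4}
$$
where $\zeta'$ is a copy of the Gaussian field $\zeta$, independent of $\omega$.

Next we absorb $\exp(\frac12\varepsilon^{-2}a_c\kappa_2[\phi]-\frac12\int\phi^2)$ into the Gaussian measure. With $\hat\kappa(\xi)=\int\cos(\xi\cdot(y_1-y_2))\,\kappa_2(dy)$, the new covariance is
$$
C(k)=\frac{\varepsilon^2\widehat{\mathfrak K}(\varepsilon k)}{1-\widehat{\mathfrak K}(\varepsilon k)\big(a_c\hat\kappa(\eta k)-\varepsilon^2\big)} .
$$
As a function of $\xi=\varepsilon k$, the denominator is even, has bounded derivatives, and is $\gtrsim(\varepsilon^2+|\xi|^2)\wedge1$. Therefore
$$
|\partial^\alpha C(k)|\lesssim_{\alpha,m}\langle k\rangle^{-2-|\alpha|}\langle\varepsilon k\rangle^{-m} \tag{2.5}
$$
for all $\alpha,m$, and $\langle k\rangle^2C(k)=1+O(\gamma^2+\varepsilon^2|k|^2)$. Periodising the kernel and dropping $\varepsilon^2$ from the denominator each change $C(x)$ by $O(1)$. A Taylor expansion in $\gamma$ then gives constants $g_1,g_2$ with
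$$
\varepsilon C^L(\eta y)=g+\gamma^2(g_1-g_2|y|^2)+O\big(\varepsilon(1+|y|^4)\big). \tag{2.6}
$$

Let $W$ be the centred Gaussian field with covariance $C$. Wick ordering with respect to $C$ turns the cumulants into
$$
\kappa^a_n(dy)=\sum_{j=0}^{8-n}\frac{\varepsilon^j}{j!}\int_{y'}\mathbb E\prod_{i=1}^j\big(b+\sqrt a\,W(\eta y_i')\big)\,\kappa_{n+j}(dy,dy'),\qquad\kappa_0:=0 .
$$
The difference $\kappa_n^a-\kappa_n$ is a polynomial in $a$ with coefficients of norm $O(\varepsilon)$. By (2.6), for $1\le n\le6$ and some constants $c_n$,
$$
\bar\kappa^a_n=p_n+\varepsilon\big(bp_{n+1}+\tfrac12ag\,p_{n+2}\big)+\varepsilon^{5/3}ac_n+O(\varepsilon^2), \tag{2.7}
$$
and this expansion may be differentiated in $a$.

Collecting terms, we obtain, with $c_{\gamma,N}$ independent of $(a,\mu)$,
$$
p_{\gamma,N}(a,\mu)=c_{\gamma,N}-\tfrac12a\rho^2+\kappa_0^a+N^{-3}\log\mathbb Ee^{-V(W)}, \tag{2.8}
$$
$$
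V(\phi)=P(\phi)+\int\Big(\frac{m_2}2{:}\phi^2{:}+m_1\phi\Big)+\varepsilon^{-1}{:}w_2[\phi]{:}+\mathcal R(\varepsilon b+\varepsilon\sqrt a\,\phi). \tag{2.9}
$$
Here $P(\phi)=\sum_{n=3}^8\varepsilon^{n-4}{:}w_n[\phi]{:}$ with $w_n=-a^{n/2}\kappa_n^a/n!$, and
$$
m_2=\varepsilon^{-2}(1-a\bar\kappa_2^a)-1,\qquad m_1=\varepsilon^{-3}\sqrt a\,(\rho-\bar\kappa_1^a). \tag{2.10}
$$
The vertex $w_2$ is $(a_c\kappa_2-a\kappa_2^a)/2\varepsilon$ minus the multiple of $\delta_0$ which makes $\bar w_2=0$.

All the $\|w_n\|$ are bounded. The constant $b$ was chosen to cancel the term of order $\varepsilon$ in $\bar\kappa_3^a$, so
$$
|\bar w_3|\lesssim\varepsilon^{5/3},\qquad \bar w_n=-a_c^{n/2}p_n/n!+O(\varepsilon)\quad(n\ge4). \tag{2.11}
$$
Moreover $\|\partial_aw_n\|\lesssim1$ for $n\ge3$, and $|\partial_a\bar w_3|\lesssim\varepsilon$.

## 3 The $\Phi^4_3$ model

A *regularisation* is a family of even symbols $C=C_\varepsilon\ge0$ which satisfy (2.5) with $m=6$ and converge pointwise to $\langle k\rangle^{-2}$. The associated *quartic model* on $\mathbb T_L$ has the potential
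$$
V(\phi)=\int\Big(\frac\lambda4{:}\phi^4{:}+\frac{\mathfrak c+r}2{:}\phi^2{:}-h\phi\Big),\qquad \mathfrak c=6\lambda^2\int_{\mathbb T_L}C^L(x)^3dx, \tag{3.1}
$$
and the partition function $\mathcal Z(r,h)=\mathbb Ee^{-V(W)}$, where $W$ has covariance $C$.

**Theorem 3.1.** *As $\varepsilon\to0$, the law of $W$ weighted by $e^{-V(W)}/\mathcal Z$ converges weakly to a measure $\mathbb Q^L_{r,h}$, and*
$$
L^{-3}\log\frac{\mathcal Z(r,h)}{\mathcal Z(0,0)}\to\mathcal P_L(r,h)
$$
*uniformly in $L\ge1$. The limits do not depend on the regularisation, and $\mathcal P=\lim_{L\to\infty}\mathcal P_L$ exists.*

The construction of $\Phi^4_3$ is classical [GJ73, BFS83], and a compactly supported cutoff is the regularisation used in [BG20]. The version stated here is a by-product of our estimates and is proved in Section 7.

We call *local* the quartic model with $C^{-1}=1+\sum_{j=1}^4\varepsilon^{2j-2}|k|^{2j}$.

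## 4 A renormalised variational problem

A *model* is either the fluid (2.9) or a quartic model. In the second case $P(\phi)=\frac\lambda4\int{:}\phi^4{:}$.

### 4.1 A decomposition into scales

Fix a smooth non-increasing function $\chi$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Set
$$
\chi_t=\chi(\langle k\rangle/t),\qquad C_t=\chi_tC,\qquad J_t=\dot C_t^{1/2},\qquad\theta_t=\chi_{t/2}.
$$
Dots denote derivatives in $t$, and integrals in $t$ start at $1$. The symbol $J_t$ is supported in $t/2\le\langle k\rangle\le t$, and (2.5) gives
$$
\int|\partial^\alpha\dot C_t(x)|(1+t|x|)\,dx\lesssim t^{|\alpha|-3}\langle\varepsilon t\rangle^{-m}. \tag{4.1}
$$

Let $B$ be a cylindrical Brownian motion on $L^2(\mathbb T_L)$, defined on a filtered probability space, and let $W_t=\int^tJ_s\,dB_s$. A *control* is a progressively measurable process $u$ with $\|u\|^2:=\int\|u_t\|_2^2dt<\infty$, such that $Z_t=\int^tJ_su_s\,ds$ satisfies $\|Z_\infty\|_4<\infty$. We omit the index $t=\infty$. Since $\theta_tJ_s=0$ for $s\ge t$, the process $Z_t^\flat:=\theta_tZ=\theta_tZ_t$ is adapted.

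We use the following variational principle [Föl85, BD98, Leh13, Üst14]. For every control,
$$
f:=-L^{-3}\log\mathbb Ee^{-V(W)}\le L^{-3}\mathbb EV(W+Z)+\tfrac12\|u\|^2=:\mathrm{Cost}(u). \tag{4.2}
$$
If the weighted measure has finite relative entropy, equality holds for some $u$ on some filtered space, and $W+Z$ then has the weighted law. We call this $u$ *optimal*. The principle applies to our models, because $V$ grows polynomially and the weighted law has all moments.

### 4.2 Moment bounds

A *$t$-field* is a Gaussian field $\int g_s\,dB_s$, with deterministic multipliers $g_s$, whose spectrum $\sigma(k)=\int|g_s(k)|^2ds$ satisfies
$$
L^{-3}\sum_k\sigma(k)\lesssim1,\qquad\sigma(k)\lesssim t^{-1}\langle k\rangle^{-2}.
$$
Examples are $t^{1/2}\dot\chi_tW$, and the translates of $s^{-1/2-|\alpha|}\partial^\alpha W_s$ for $s\gtrsim t$. The field $\varepsilon^{1/2}W$ is an $\varepsilon^{-1}$-field, and for the fluid so is every $\varepsilon^{1/2}(\varepsilon\partial)^\alpha W$.

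A *$t$-polynomial* is an integral, against a measure of bounded total variation, of Wick products of boundedly many $t$-fields. By Wick's theorem, a product of two $t$-polynomials is a $t$-polynomial. We say that it has *order $\ge j$* if its chaos components of degree below $j$ vanish.

**Lemma 4.1.** *A $t$-polynomial $O$ satisfies $\|O\|_q\lesssim1$ for all $q<\infty$. If it has order $\ge2$, then $\|O\|_{H^{-3/4}}\lesssim t^{-3/4}$. If it has order $\ge1$, then $\|O\|_{H^{-3/4}}\lesssim t^{-1/2}$ and*
$$
|(O,f_1f_2f_3)|\lesssim t^{-1/16}H^{15/16} \tag{4.3}
$$
*whenever $H\ge1$ and $\|f_i\|_4^4+\|f_i\|_{H^{1/4}}^2\lesssim H$.*

*Proof.* The first bound is hypercontractivity. The spectrum of a Wick product of $n$ fields is at most $n!$ times the convolution of their spectra. One spectrum gives mass $\lesssim s/t$ to any ball of radius $s\ge1$. A convolution of two has density $\lesssim t^{-2}\langle k\rangle^{-1}$, so it gives mass $\lesssim(s/t)^2$. Further convolutions preserve these bounds. Thus order $\ge j$ implies $\|\chi_sO\|_q\lesssim(s/t)^{j/2}$ for $j=1,2$. Summing over dyadic $s$ gives the Sobolev bounds.

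For (4.3), take $s=t^{1/2}$. Interpolation between $L^2$ and $L^4$ gives
$$
\|(1-\chi_s)f_i\|_{16/7}\lesssim s^{-3/16}H^{7/16}. \tag{4.4}
$$
By Hölder's inequality with exponents $16,\frac{16}7,4,4$, replacing each $f_i$ by $\chi_sf_i$ costs $t^{-3/32}H^{15/16}$. We may then replace $O$ by $\chi_{6s}O$, whose $L^4$ norm is $\lesssim t^{-1/4}$. ∎

Let $P_t$ be defined like $P$, with Wick ordering relative to $C_t$, and let $DP_t$ be its $L^2$ gradient. The processes
$$
\mathcal B_t=DP_t(W_t),\qquad\mathcal A_t=\partial_sDP_t(W_t+s)\big|_{s=0}
$$
are martingales.

**Lemma 4.2.** *There are $t$-polynomials $O_t$ of order $\ge1$ and $O_t'$ of order $\ge2$ such that*
$$
\mathcal A_t=3\lambda{:}W_t^2{:}+\varepsilon^{1/6}\langle\varepsilon t\rangle^2\,t\,O_t,\qquad\mathcal B_t=\lambda{:}W_t^3{:}+\varepsilon^{1/6}\langle\varepsilon t\rangle^2\,t^{3/2}O_t' . \tag{4.5}
$$
*Moreover $\|\mathcal A_t\|_q\lesssim t\wedge\varepsilon^{-1}$ and $\|\mathcal B_t\|_q\lesssim(t\wedge\varepsilon^{-1})^{3/2}$. For the fluid, $\partial_a\mathcal A_t$ and $\partial_a\mathcal B_t$ obey the same norm bounds.*

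*Proof.* Only the fluid needs an argument. We measure each contribution in units of $t$ for $\mathcal A_t$, and of $t^{3/2}$ for $\mathcal B_t$.

A vertex with $5\le n\le8$ contributes $(\varepsilon^2t)^{(n-4)/2}$. Replacing $w_4$ by $\frac\lambda4\delta_0$ costs $\eta t+\varepsilon$. For $n=3$ we use
$$
z_1z_2z_3=\tfrac13\sum_iz_i^3-\tfrac16\Big(\sum_iz_i\Big)\sum_{i<j}(z_i-z_j)^2 .
$$
It shows that $w_3[\phi]-\bar w_3\int\phi^3$ is $\eta^2$ times a bounded superposition of cubic expressions containing two derivatives. This vertex therefore contributes $\varepsilon^{-1}|\bar w_3|t^{-1/2}+\varepsilon^{-1}\eta^2t^{3/2}$. All these quantities are $\lesssim\varepsilon^{1/6}\langle\varepsilon t\rangle^2$, which proves (4.5).

The same count with $\varepsilon^{-1}$-fields bounds $\mathcal A$ and $\mathcal B$, and the martingale property covers $t\ge\varepsilon^{-1}$. For the derivatives, repeat the count with the bounds stated after (2.11). ∎

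Let $Y_t=-\int^t\dot C_s\mathcal B_s\,ds$. By (4.1) and (4.5), $t^{3/2}\langle\varepsilon t\rangle^4\dot Y_t$ is a $t$-polynomial of order $\ge2$, with frequencies of size $t$. Hence
$$
\|Y_t\|_q+\|Y_t\|_{H^{1/4}}\lesssim1,\qquad\|(1-\chi_s)Y_t\|_q\lesssim s^{-1/2}\langle\varepsilon s\rangle^{-1},\qquad\|\nabla Y\|_q\lesssim\varepsilon^{-1/2}. \tag{4.6}
$$

### 4.3 The renormalised cost

We define the counterterms $\mathfrak c=\int\dot{\mathfrak c}_t\,dt$ and $\mathfrak d=\int\dot{\mathfrak d}_t\,dt$ by
$$
\dot{\mathfrak c}_t=(\mathcal A_t,\dot C_t\mathcal A_t),\qquad\dot{\mathfrak d}_t=(\mathcal A_t,\dot C_t\mathcal B_t),
$$
and the vacuum energy by
$$
\mathcal E=\int\Big(-\tfrac12(\mathcal B_t,\dot C_t\mathcal B_t)-(\mathcal A_t\dot C_t\mathcal B_t,\theta_tY)+\big(\mathcal A_t,\dot\theta_tY\cdot(1-\theta_t)Y_t\big)\Big)dt .
$$
In a quartic model $\mathfrak d=0$, and $\mathfrak c$ agrees with (3.1). For the fluid, Lemma 4.2 gives
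$$
|\mathfrak c|\lesssim|\log\varepsilon|,\qquad|\mathfrak d|+|\partial_a\mathfrak c|+|\partial_a\mathfrak d|+|\partial_a\mathcal E|\lesssim\varepsilon^{-1}. \tag{4.7}
$$

Until the end of Section 6 we define $r,h$ for the fluid by $m_2=\mathfrak c+r$ and $m_1=\mathfrak d-h$. In all models we allow $h$ to be a function of $x$. We assume $|r|+\|h\|_\infty\le M$ for a fixed $M$, and all estimates are uniform over such data.

For a control $u$, put
$$
F(u)=(\mathcal B,Z)+\tfrac12(\mathcal A,Z^2)+\lambda(W,Z^3)+(\mathfrak c+r)\big(W+\tfrac12Z,Z\big)+(\mathfrak d-h,Z)+\tfrac12\|u\|^2. \tag{4.8}
$$
In a quartic model, $\mathrm{Cost}(u)=F(u)+\frac\lambda4\|Z\|_4^4$. Following [BG20], we introduce
$$
K_t=Z_t-Y_t,\qquad l_t=u_t+J_t(\mathcal B_t+\mathcal A_tZ_t^\flat),\qquad\mathcal H=1+\|Z\|_4^4+\|l\|^2 . \tag{4.9}
$$
Then $\dot K_t=J_tl_t-\dot C_t(\mathcal A_tZ_t^\flat)$. The integral of the first term has $H^1$ norm $\lesssim\|l\|$, by the Cauchy–Schwarz inequality for each Fourier mode. The second term has $H^s$ norm $\lesssim t^{s-2}\langle\varepsilon t\rangle^{-6}\|Z\|_4$. Therefore
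$$
\sup_t\|K_t\|_{H^{7/8}}+\|Z\|_{H^{1/4}}\lesssim\mathcal H^{1/2},\qquad\|\nabla K\|_2\lesssim|\log\varepsilon|\,\mathcal H^{1/2}. \tag{4.10}
$$

When we compare two models, they have the same $L,r,h$ and the same Brownian motion. Primes refer to the second model.

**Proposition 4.3.** *We have $F(u)=\mathcal E+\frac12\|l\|^2+\Phi$, where $|\Phi|\lesssim\mathcal H^{15/16}$. Moreover, if $\varepsilon,\varepsilon'\to0$, if $\mathcal H,\mathcal H'$ stay bounded and if $\sup_t\|K_t-K_t'\|_2\to0$, then $\Phi-\Phi'\to0$.*

*Proof.* Differentiating $Z_t^\flat Z_t-\frac12(Z_t^\flat)^2$ gives
$$
\tfrac12Z^2=\int\big(Z_t^\flat\,J_tu_t+\dot Z_t^\flat\,(1-\theta_t)Z_t\big)\,dt .
$$
The integrand is adapted, so in pairing it with $\mathcal A$ we may replace $\mathcal A$ by $\mathcal A_t$. Likewise $(\mathcal B,Z)=\int(\mathcal B_t,J_tu_t)\,dt$. We complete the square in $u$, and use that $Y$ is orthogonal to $W$ and to deterministic functions. This gives the stated identity with
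$$
\Phi=(rW-h,K)+\frac r2\|Z\|_2^2+\int\sum_{i=1}^4\Phi_t^i\,dt,
$$
where
$$
\begin{aligned}
\Phi^1_t&=(\dot{\mathfrak d}_t+\dot{\mathfrak c}_tW,K)-(\mathcal A_t\dot C_t\mathcal B_t,\theta_tK),\\
\Phi^2_t&=\tfrac12\dot{\mathfrak c}_t\|Z\|_2^2-\tfrac12\big(\mathcal A_tZ_t^\flat,\dot C_t(\mathcal A_tZ_t^\flat)\big),\\
\Phi^3_t&=\big(\mathcal A_t,\ \dot\theta_tK\cdot(1-\theta_t)Y_t+\dot\theta_tZ\cdot(1-\theta_t)K_t\big),\\
\Phi^4_t&=\lambda(\dot\chi_tW,Z^3).
\end{aligned}
$$
The terms outside the integral are $\lesssim\mathcal H^{1/2}$, since $\|W\|_{H^{-3/4}}\lesssim1$. We claim that
$$
|\Phi^i_t|\lesssim t^{-17/16}\mathcal H^{15/16}. \tag{4.11}
$$

*The term $\Phi^1$.* It equals
$$
(\dot{\mathfrak d}_t+\dot{\mathfrak c}_tW,(1-\theta_t)K)+(S_t,\theta_tK),\qquad S_t=\dot{\mathfrak d}_t+\dot{\mathfrak c}_tW_t-\mathcal A_t\dot C_t\mathcal B_t .
$$
In the first pairing the constant drops out for $t\ge4$, and $|\dot{\mathfrak c}_t|\,\|(1-\theta_t)W\|_{H^{-3/4}}\lesssim t^{-5/4}$.

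The field $t^{1/2}S_t$ is a $t$-polynomial of order $\ge1$. By Lemma 4.1, the components of $S_t$ of degree at least two have $H^{-3/4}$ norm $\lesssim t^{-5/4}$. In the first chaos, the corrections in (4.5) contribute $\lesssim\varepsilon^{1/6}\langle\varepsilon t\rangle^{-2}t^{-1}\le t^{-7/6}$ to this norm. The main terms give
$$
18\lambda^2\int\dot C_t(y)\,C_t^L(y)^2\,\big(W_t-W_t(\cdot+y)\big)\,dy,
$$
whose norm is $\lesssim t^{-2}\|\nabla W_t\|_{H^{-3/4}}\lesssim t^{-5/4}$. Now apply (4.10).

*The term $\Phi^2$.* The second pairing is
$$
\int\dot C_t(y)\,\big(\mathcal A_t\,\mathcal A_t(\cdot+y),\ Z_t^\flat\,Z_t^\flat(\cdot+y)\big)\,dy .
$$
By (4.3), replacing $\mathcal A_t\mathcal A_t(\cdot+y)$ by its mean costs at most the right-hand side of (4.11). Next,
$$
\big|(Z_t^\flat,Z_t^\flat(\cdot+y))-\|Z\|_2^2\big|\lesssim(|y|+t^{-1})^{1/4}\mathcal H^{3/4}.
$$
After this second replacement, the pairing equals $\dot{\mathfrak c}_t\|Z\|_2^2$.

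*The term $\Phi^3$.* By (4.6) and (4.10), the first product contributes $\lesssim t\cdot t^{-15/8}\cdot t^{-1/2}\mathcal H^{1/2}$. As in (4.4), $\|\dot\theta_tZ\|_{16/7}\lesssim t^{-19/16}\mathcal H^{7/16}$. So the second product contributes $\lesssim t\cdot t^{-19/16}\cdot t^{-7/8}\mathcal H^{15/16}$.

*The term $\Phi^4$.* Write $Z=Z_<+Y_>+K_>$, where $f_<=\chi_{t/8}f$ and $f_>=f-f_<$. We have $\|\dot\chi_tW\|_q\lesssim t^{-1/2}$ and, by interpolation, $\|K_>\|_{16/7}\lesssim t^{-21/32}\mathcal H^{7/16}$. So all terms of $Z^3$ containing $K_>$ satisfy (4.11). The terms with at least two factors $Y_>$ are $\lesssim t^{-3/2}\mathcal H^{1/4}$. The term $Z_<^3$ drops out by its Fourier support. For the remaining term $3Y_>Z_<^2$, apply (4.3) to $t\,\dot\chi_tW\cdot Y_>$, which is a $t$-polynomial of order $\ge1$.

This proves (4.11).

For the last assertion, note that $C-C'\to0$ locally with all derivatives. Hence $\|W-W'\|_{H^{-3/4}}\to0$. For fixed $t$, the kernel of $\dot C_t-\dot C_t'$ tends to zero in $L^1$. By (4.5), the differences of $\dot\chi_tW,\mathcal A_t,\mathcal B_t,Y_t$ and $Y$ tend to zero in every $\|\cdot\|_q$. By interpolation, $\|K-K'\|_{H^{3/4}}\to0$, and $\|Z-Z'\|_q\to0$ for $q<4$. Hölder's inequality now gives $\Phi_t^i-\Phi_t'^{\,i}\to0$, and (4.11) allows us to integrate in $t$. ∎

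## 5 The irrelevant terms

This section concerns the fluid.

### 5.1 A priori bounds

Let
$$
N_jf(x)=\max_{|\alpha|\le j}\ \sup_{|y-x|\le\varepsilon}|(\varepsilon\partial)^\alpha f(y)| .
$$
For $q>3$, Sobolev's inequality gives $\|N_jf\|_q\lesssim\sum_{|\alpha|\le j+1}\|(\varepsilon\partial)^\alpha f\|_q$. We call a family of controls *tame* if there are constants $M_j$ such that
$$
\big\|\big(N_j(\varepsilon Z)-M_j\big)_+\big\|_q\lesssim_{j,q}\varepsilon^{1/2}\qquad\text{for all }j,q .
$$

**Lemma 5.1.** *The optimal controls are tame.*

*Proof.* The field $W+Z$ has the form (2.4). A non-constant $h$ only changes the law of $\omega$ and adds the shift $\varepsilon^2\widehat{\mathfrak K}(\varepsilon k)h$. Because of the hard core, $N_j(\varepsilon X_\gamma)$ is bounded by a deterministic constant, and $\rho$ is bounded by (2.10). Finally, $\|N_jW\|_q+\|N_j\zeta'\|_q\lesssim\varepsilon^{-1/2}$. ∎

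For a tame control, the set $\{|\varepsilon Z|>M_0+1\}$ has $\mathbf E$-measure $O(\varepsilon^q)$ for every $q$. Hence $\varepsilon^{k-4}\mathbf E|Z|^k\lesssim\mathcal H$ for every real $k\ge4$. Also $\|\nabla K\|_q\lesssim\varepsilon^{-2}$, which we interpolate with (4.10). Writing $s+$ and $s-$ for exponents slightly above and below $s$, we get
$$
\|Z\|_{k+}^k\lesssim\varepsilon^{(4-k)-}\mathcal H\quad(k\ge4),\qquad\|\nabla K\|_{2+}^2\lesssim\varepsilon^{0-}\mathcal H,\qquad\|\nabla Z\|_{2+}^2\lesssim\varepsilon^{-1}\mathcal H. \tag{5.1}
$$

### 5.2 Reduction of the cost

Let $U_\varepsilon(z)=\varepsilon^{-4}U(\varepsilon\sqrt{a_c}\,z)$, and let $U_8$ be the Taylor polynomial of $U$ of degree $8$.

**Proposition 5.2.** *For tame controls, $\mathrm{Cost}(u)=F(u)+\mathbf EU_\varepsilon(Z)+o(1)\mathcal H$.*

*Proof.* We use Hölder's inequality throughout, together with (5.1) and the bound $\|f(\cdot+y)-f\|_q\le|y|\,\|\nabla f\|_q$. Recall that $\eta=\varepsilon^{4/3}$.

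*Step 1: the quadratic vertex.* Since $\bar w_2=0$, the form $w_2[\phi]$ is a superposition of squared increments. Since $W$ and $Y$ are orthogonal, its contribution is
$$
\lesssim\varepsilon^{-1}\eta^2\big(\|\nabla W\|_2\|\nabla K\|_2+\|\nabla Z\|_2^2\big)\lesssim\varepsilon^{\frac16-}\mathcal H .
$$

*Step 2: the polynomial $P$.* Expand $\varepsilon^{n-4}{:}w_n[W+Z]{:}$ into terms with $k$ factors $Z$ and a Wick product of $j=n-k$ factors $W$. That product is $O(\varepsilon^{-j/2})$ in every $L^q$.

* The terms with $k=0$ have mean zero. Those with $k=1$ sum to $(\mathcal B,Z)$.
* For $k=2$, use $z_1z_2=\frac12(z_1^2+z_2^2)-\frac12(z_1-z_2)^2$. The sum is $\frac12(\mathcal A,Z^2)$, up to $\varepsilon^{-3/2}\eta^2\|\nabla Z\|_{2+}^2\lesssim\varepsilon^{1/6}\mathcal H$.
* For $k=3$ and $j=1$, we move the three factors $Z$ to the position of $W$, at a cost $\varepsilon^{-1/2}\eta\|\nabla Z\|_{2+}\|Z\|_4^2\lesssim\varepsilon^{1/3}\mathcal H$. By (2.11), the result is $\lambda(W,Z^3)+O(\varepsilon^{1/2})\mathcal H$.
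* For $k=3$ and $j=2$, the bound (4.3) with $t=\varepsilon^{-1}$ gives $O(\varepsilon^{1/16})\mathcal H$.
* For $k=3$ and $j\ge3$, the term is $\lesssim\varepsilon^{j/2-1}\mathcal H$. For $k\ge4$ and $j\ge1$, it is $\lesssim\varepsilon^{\frac j2-}\mathcal H$.

The case $j=0$ remains. The polynomial $\prod z_i-\frac1n\sum z_i^n$ vanishes to second order on the diagonal. So replacing $w_n[Z]$ by $\bar w_n\int Z^n$ produces errors which, up to translations of the factors, have the form
$$
\varepsilon^{5/3}\,\mathbf E\big[|Z|\,|\varepsilon Z|^{n-3}(|\nabla Y|^2+|\nabla K|^2)\big]\lesssim\varepsilon^{\frac23-}\mathcal H .
$$
Here we used $\|Z\|_4\le\mathcal H$ against $\nabla Y$, and $\|Z\|_q\lesssim\varepsilon^{-1}$ against $\nabla K$. By (2.11), the local terms sum to $\varepsilon^{-4}\mathbf EU_8(\varepsilon\sqrt{a_c}Z)+o(1)\mathcal H$.

*Step 3: the remainder.* Let $\psi=\varepsilon b+\varepsilon\sqrt a\,(W+Z)$. Then $\varepsilon^{-4}\mathbf E\psi^8\lesssim\mathcal H$.

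Let $\mathfrak n$ be a $\mathbb Z^3$-periodic measure with mass $\bar{\mathfrak n}$ per cell. Then $\Delta^{-7}(\mathfrak n-\bar{\mathfrak n})$ is a bounded function, so for smooth $G$ on $\mathbb T_N$,
$$
\Big|\int G\,d\mathfrak n-\bar{\mathfrak n}\int G\Big|\lesssim\int|\Delta^7G| .
$$
We apply this to products of translates of $\psi(\eta\,\cdot)$. Each derivative gains a factor $\gamma$. At a cost $\varepsilon^{-4}\gamma^{14}=\gamma^2$ per unit volume of $\mathbb T_L$, we may therefore replace the polynomial in $\mathcal R$ by the lattice sum $\mathcal T$ of (A.1). In the same way we may replace $\int\psi^8d\mathfrak m$ by a multiple of $\int\psi^8dx$.

For a large constant $M'$, let $\mathcal S=\{|\psi|+\varepsilon|\nabla\psi|>M'\}$ and
$$
\tilde\psi=\psi\cdot\min\big(1,2\varepsilon^{-1}\operatorname{dist}(\cdot,\mathcal S)\big).
$$
Then $\tilde\psi(\eta\,\cdot)$ is bounded by $M'$ and has Lipschitz constant $O(\gamma)$. By tameness, the $\varepsilon$-neighbourhood of $\mathcal S$ has $\mathbf E$-measure $O(\varepsilon^q)$ for every $q$, and $N_0\psi$ has bounded moments. By the hard core, a change of the field changes $\mathcal F_N$ by at most a constant times the sum of its suprema over unit cells. So replacing $\psi$ by $\tilde\psi$ in $\mathcal F_N$, in $\mathcal T$ and in $\int(U-U_8)$ costs $o(1)$. Lemma A.2 now gives
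$$
L^{-3}\mathbb E\mathcal R(\psi)=\varepsilon^{-4}\mathbf E(U-U_8)(\psi)+o(1)\mathcal H .
$$
Finally, $|(U-U_8)'(s)|\lesssim s^8$ almost everywhere, and $\|\psi-\varepsilon\sqrt{a_c}Z\|_q\lesssim\varepsilon^{1/2}$. Replacing $\psi$ by $\varepsilon\sqrt{a_c}Z$ therefore costs $\varepsilon^{\frac12-}\mathcal H$. Adding the three steps proves the claim. ∎

For quartic models we set $U_\varepsilon(z)=\frac\lambda4z^4$. Proposition 5.2 then holds for all controls, with no error.

## 6 Comparison of the free energies

### 6.1 Transfer of controls

Fix an even Schwartz probability density whose Fourier transform is supported in the unit ball. Let $\varrho$ denote convolution with its rescaling to length $1/S$.

**Lemma 6.1.** *For all $H\ge1$ and $\delta\in(0,1)$ there are $S$ and $\varepsilon_0$ with the following property. Let $\varepsilon,\varepsilon'\le\varepsilon_0$, and let $u$ be a control for the first model with $\mathcal H\le H$. Then the second model has a control $u'$ with $\mathcal H'\lesssim H$ and*
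$$
\|Z'-\varrho Z\|_4\le\delta,\qquad F'(u')-\mathcal E'\le F(u)-\mathcal E+\delta,\qquad\|Z'\|_q\lesssim1+\|\varrho Z\|_q .
$$
*If the second model is the fluid and all $\|\varrho Z\|_q$ are bounded, then $u'$ is tame.*

*In addition, every model has a control with $\mathcal H$ and all $\|Z\|_q$ bounded, which is tame in the case of the fluid.*

*Proof.* Let $\tilde{\mathcal A}_t=\mathcal A_t'\mathbf 1_{|\mathcal A_t'|\le t^{3/2}}$, so that $\|\mathcal A_t'-\tilde{\mathcal A}_t\|_4\lesssim t^{1/2}$. Consider the linear equation
$$
Z_t'=Y_t'+\varrho K_t-\int^t(1-\varrho)\,\dot C_s'\big(\tilde{\mathcal A}_s\,\theta_sZ'\big)\,ds. \tag{6.1}
$$
By (4.1), the integral is an operator in $Z'$ of norm $\lesssim\int(s/S\wedge1)s^{-3/2}ds\lesssim S^{-1/2}$ on every $L^q$. For large $S$, Picard iteration gives a solution with the stated $L^q$ bound. For the fluid, (4.1) holds for all $m$, so the same bound holds for $(\varepsilon'\partial)^\alpha Z'$. This gives tameness.

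The multiplier $\tau=(C/C')^{1/2}$ tends to $1$ uniformly on $|k|\le S$, and $J_t'\tau=J_t$. The Picard iterates are adapted, so $Z'$ comes from a control, for which
$$
l_t'=\tau\varrho l_t+\varrho\big(J_t'(\mathcal A_t'\theta_tZ')-\tau J_t(\mathcal A_t\theta_tZ)\big)+(1-\varrho)J_t'\big((\mathcal A_t'-\tilde{\mathcal A}_t)\theta_tZ'\big). \tag{6.2}
$$

In the rest of the proof, constants may depend on $H$, and $o(1)$ refers to $\varepsilon,\varepsilon'\to0$ at fixed $S$. From (6.1), (4.10) and $\|(1-\varrho)Y\|_4\lesssim S^{-1/2}$ we get
$$
\sup_t\|K_t'-K_t\|_2+\|Z'-\varrho Z\|_4\lesssim S^{-1/2}+o(1).
$$
By interpolation, $\|Z'-Z\|_3\lesssim S^{-1/12}+o(1)$.

The second term in (6.2) vanishes for $t>4S$. For smaller $t$ its $L^2$ norm is $\lesssim t^{-1/2}\|Z'-Z\|_3+o(1)$. The third term has $L^2$ norm $\lesssim(t/S\wedge1)t^{-1}$. Hence
$$
\|l'\|\le\|l\|+O\big(S^{-1/12}\sqrt{\log S}\big)+o(1).
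$$
Proposition 4.3 now gives the bound on $F'$, if we choose first $S$ and then $\varepsilon_0$.

For the last assertion, omit $\varrho K_t$ from (6.1) and fix a large $S$. The terms containing $\tau$ then disappear from (6.2), and $\|l'\|^2\lesssim\log S$. ∎

### 6.2 Bounds for the local model

An $L^4$ bound does not prevent the quartic energy from concentrating in rare parts of a large torus. The next lemma excludes this.

**Lemma 6.2.** *Fix $\varepsilon$ and let $C$ be the local covariance. Let $Q(x,z)$ satisfy $Q(x,0)=0$ and, for some $c>0$,*
$$
z\,\partial_zQ\ge cz^4-c^{-1},\qquad|\partial_zQ|\le c^{-1}(1+|z|^3).
$$
*Under the Gaussian measure weighted by $\exp(-\int Q(x,\phi(x))\,dx)$, the norms $\|\phi\|_{9/2}$ and $\|\varrho\phi\|_q$ are bounded in terms of $\varepsilon,c,S,q$ only.*

*Proof.* Let $\beta\le\frac12$ be a small multiple of the periodisation of $e^{-\delta\langle x-x_0\rangle}$. Then $|\partial^\alpha\beta|\lesssim\delta\beta$ for $1\le|\alpha|\le4$. The Cameron–Martin norm is a weighted sum of the $L^2$ norms of $\nabla^jf$, $0\le j\le4$. By Leibniz' rule, multiplication by $1-\beta$ does not increase it if $\delta$ is small.

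Integrating $\partial_zQ$ along the segment from $z$ to $z-\beta(z-w)$ gives, for some $c'>0$,
$$
Q\big(x,z-\beta(z-w)\big)\le Q(x,z)-c'\beta z^4+\beta(1+w^4)/c' .
$$
We now use the variational principle with $J_t=C^{1/2}$ on a unit time interval. Take the optimal $Z$ for the potential $Q-c'\beta z^4$, and use $(1-\beta)Z$ as a competitor for $Q$. This yields
$$
\log\mathbb E\exp\Big(c'\int\beta\phi^4\Big)\lesssim\int\beta\lesssim1 .
$$
So the $L^4$ norm of $\phi$ on each unit cube has bounded moments of all orders. Summing over cubes bounds $\|\varrho\phi\|_q$.

Comparing the optimal control for $Q$ with the zero control gives $\|\phi\|_{H^1}\lesssim1$. On a unit cube, $\int|\phi|^{9/2}\lesssim\|\phi\|_{L^4}^3\|\phi\|_{H^1}^{3/2}$. Hölder's inequality now bounds $\|\phi\|_{9/2}$. ∎

### 6.3 Convergence

**Proposition 6.3.** *There is a function $f_*(L,r,h)$, bounded for $|r|+\|h\|_\infty\le M$, such that $f-\mathcal E-f_*\to0$ as $\varepsilon\to0$. This holds for the fluid and for every quartic model, uniformly in $L,r,h$.*

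*Proof.* Write $\bar f=f-\mathcal E$. By Assumption 2.2 there is $c_0\in(0,\lambda/4)$ such that $U_\varepsilon(z)\ge2c_0z^4$ for $|\varepsilon z|\le M_0+1$, with $M_0$ from Lemma 5.1.

The last assertion of Lemma 6.1 gives $\bar f\lesssim1$. For the optimal control, Propositions 4.3 and 5.2 give $\bar f\ge c\mathcal H-O(\mathcal H^{15/16})$. So $\bar f$ is bounded, and optimal controls satisfy $\mathcal H\le H$ for a constant $H$.

Given $\delta$, take $S$ and $\varepsilon_0$ from Lemma 6.1. Fix a local model with parameter $\varepsilon_1\le\varepsilon_0$, and denote its quantities by the subscript $1$. We claim that, uniformly in the data,
$$
|\bar f-\bar f_1|\le O(\delta)+o(1)\qquad(\varepsilon\to0). \tag{6.3}
$$
For the local models themselves, (6.3) shows that $\bar f$ is uniformly Cauchy, which defines $f_*$. For the other models it then proves the proposition.

*Upper bound.* Let $u_1$ be optimal. By Lemma 6.2, all $\|\varrho Z_1\|_q$ are bounded. Lemma 6.1 transfers $u_1$ to a control $u$ with bounded $\|Z\|_q$, to which Proposition 5.2 applies. Since $|U_\varepsilon(z)-\frac\lambda4z^4|\lesssim\varepsilon|z|^5$ and $\|Z\|_4\le\|Z_1\|_4+\delta$,
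$$
\bar f\le F(u)-\mathcal E+\tfrac\lambda4\|Z\|_4^4+o(1)\le\bar f_1+O(\delta)+o(1).
$$

*Lower bound.* For $R\ge1$, let $q_R(z)=z^4$ for $|z|\le R$, continued by its tangents. Set
$$
G_R=c_0z^4+(\tfrac\lambda4-c_0)q_R,\qquad D_R=\tfrac\lambda4z^4-G_R\ge0 .
$$
For fixed $R$ we have $U_\varepsilon\ge(1-o(1))G_R$ on $|\varepsilon z|\le M_0+1$. Indeed, Taylor's formula applies when $|z|\le\varepsilon^{-1/2}$, and $G_R\le2c_0z^4$ for larger $|z|$.

Let $u$ be optimal, and transfer it to a control $u_1$. Since $G_R$ is convex, $\mathbf EG_R(Z)\ge\mathbf EG_R(\varrho Z)$. Since $|G_R'|\le\lambda|z|^3$, it follows that
$$
\bar f\ge\mathrm{Cost}_1(u_1)-\mathbf ED_R(Z_1)-\mathcal E_1-O(\delta)-o(1),
$$
with $O(\delta)$ independent of $R$.

We have $|D_R'(z)|\lesssim R^{-1/2}|z|^{7/2}$. So replacing $D_R(Z_1)$ by $D_R(W_1+Z_1)$ costs $O_{\varepsilon_1}(R^{-1/2})$. By (4.2), the first two terms are then at least the free energy $f_{1,R}$ of the potential $V_1-\int D_R$.

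Up to an additive constant, this potential satisfies the hypotheses of Lemma 6.2 uniformly in $R$. Jensen's inequality under its Gibbs measure gives
$$
f_1\le f_{1,R}+\mathbf ED_R(\phi)\le f_{1,R}+O_{\varepsilon_1}(R^{-1/2}).
$$
Choosing $R$ large proves (6.3). ∎

## 7 Proof of Theorem 2.3

We prove Theorem 3.1 along the way.

*The limit on a torus.* In a quartic model, $\mathcal E$ does not depend on $(r,h)$. So Proposition 6.3 gives the uniform convergence in Theorem 3.1, with
$$
\mathcal P_L(r,h)=f_*(L,0,0)-f_*(L,r,h).
$$
This function is convex and bounded on bounded sets, hence locally Lipschitz, uniformly in $L$.

Replacing $h$ by $h+\varphi$ shows that the Laplace transforms converge. They are bounded for bounded $\|\varphi\|_\infty$, so the Fourier modes have bounded second moments and the measures are tight in $H^{-2}$. They therefore converge to the measure $\mathbb Q^L_{r,h}$ with Laplace transform
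$$
\varphi\mapsto\exp\big(L^3\mathcal P_L(r,h+\varphi)-L^3\mathcal P_L(r,h)\big).
$$

*Choice of the parameters.* From now on $(r,h)$ are as in (2.1). We denote the fluid's parameters from Section 4 by $\tilde r=m_2-\mathfrak c$ and $\tilde h=\mathfrak d-m_1$. By (2.7), (2.10) and (4.7),
$$
\varepsilon^2\tilde r=1-\frac a{a_c}+3\lambda g\varepsilon+o(\varepsilon),\qquad\varepsilon^2\partial_a\tilde r=-\frac1{a_c}+O(\varepsilon).
$$
So $\tilde r$ has a unique zero $a_0=:a_{\gamma,N}$ in our interval of values of $a$, and (2.1) gives $\tilde r=r+O(\varepsilon)$.

The function
$$
\mathfrak z(a)=a(\bar\kappa_1^a-\rho_\gamma)+\varepsilon^3\sqrt a\,\mathfrak d
$$
and its derivative are $O(\varepsilon^{5/3})$, by (2.7), (4.7) and $p_3=0$. We set
$$
\mu_{\gamma,N}=\nu_c+\varepsilon b-a_0\rho_\gamma-\mathfrak z(a_0),\qquad e_{\gamma,N}=\tfrac12\rho_\gamma^2+\partial_a\kappa_0^a\big|_{a=a_0}. \tag{7.1}
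$$
Under (2.1) we have $a\rho=a\rho_\gamma+\sigma$, where $\sigma=\mathfrak z(a_0)-\sqrt{a_c}\,\varepsilon^3h$. Hence
$$
\tilde h=\varepsilon^{-3}a^{-1/2}\big(\mathfrak z(a)-\sigma\big)=h+O(\varepsilon^{2/3}).
$$

At fixed $\gamma$, the quantities $\kappa_n^a$, $\mathfrak c$ and $\mathfrak d$ depend on $N$ only through periodised covariances. They converge as $N\to\infty$, by dominated convergence. Since $\partial_a\tilde r$ is bounded away from zero, the constants $a_{\gamma,N},\mu_{\gamma,N},e_{\gamma,N}$ converge too.

*The density field.* By Proposition 6.3, the Laplace transforms of the field $\phi$ in (2.4) converge to those of $\mathbb Q^L_{r,h}$, uniformly for bounded $\|\varphi\|_\infty$. In (2.4) we have $a/a_c\to1$, the constant term is $O(\varepsilon^{2/3})$, and the covariance of $\zeta'$ has operator norm at most $\varepsilon^2$. So the same convergence holds for $X_\gamma$. Tightness follows as above, which proves assertion 1.

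*The pressure.* In (2.8) we have
$$
\tfrac12a\rho^2=\tfrac12a\rho_\gamma^2+\rho_\gamma\sigma+\frac{\sigma^2}{2a}.
$$
For bounded $(r,h)$, the last term varies by $o(\varepsilon^4)$. The function $\kappa_0^a$ differs from its tangent at $a_0$ by $O(\varepsilon^5)$, and $\mathcal E$ varies by $O(\varepsilon)$, by (4.7).

Let $\Pi_{\gamma,N}$ be the expression under the limit in (2.2), formed with $p_{\gamma,N}$ and the constants at finite $N$. Then (2.8) and Proposition 6.3 give
$$
\lim_{\gamma\to0}\ \sup_{N\ge\gamma^{-4}}\big|\Pi_{\gamma,N}(r,h)-\mathcal P_{\gamma^4N}(r,h)\big|=0, \tag{7.2}
$$
locally uniformly in $(r,h)$. The functions $p_{\gamma,N}$ are Lipschitz uniformly in $N$, so $\Pi_{\gamma,N}$ converges as $N\to\infty$ to the expression in (2.2). Assertion 2 therefore follows once $\lim_L\mathcal P_L$ is known to exist.

*The infinite-volume limit.* With a compactly supported cutoff, $\mathcal Z$ is a finite-dimensional integral depending continuously on $L$. By uniform convergence, $\mathcal P_L$ is continuous in $L$.

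Fix $\delta>0$. By (7.2), for every sufficiently small $s=\gamma^4$ there is $n$ such that $|\mathcal P_{Ns}-\mathcal P_{ns}|\le\delta$ for all $N\ge n$. By Baire's theorem, a single $n$ works for all $s$ in some interval $I$. Shrink $I$ so that $\mathcal P_{ns}$ varies by at most $\delta$ on it. Since $\bigcup_{N\ge n}NI$ contains a half-line, the oscillation of $\mathcal P_L$ at infinity is at most $3\delta$. This completes the proofs of assertion 2 and of Theorem 3.1.

### 7.1 The renormalisation constant

By (4.5),
$$
\dot{\mathfrak c}_t=6\lambda^2\,\partial_t\!\int(C_t^L)^3+O\big(\varepsilon^{1/6}t^{-1}\langle\varepsilon t\rangle^{-2}\big).
$$
The scales $t\ge\varepsilon^{-1}$ contribute $O(1)$ to $\mathfrak c$. For smaller $t$, replacing $C$ by $\langle k\rangle^{-2}$ changes $\dot{\mathfrak c}_t$ by $O((\gamma^2+\varepsilon^2t^2)/t)$. Hence
$$
\mathfrak c=6\lambda^2\int_{\varepsilon<|x|<1}\frac{dx}{(4\pi|x|)^3}+O(1)=\frac{9\lambda^2}{8\pi^2}\log\frac1\gamma+O(1).
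$$
The equation $\tilde r=0$ reads $a_0\bar\kappa_2^{a_0}=1-\varepsilon^2(\mathfrak c+1)$. Inserting (2.7) gives (2.3), with $c_*=-a_c^2c_2$. The expansion of $\mu_\gamma$ follows from (7.1). This proves assertion 3. ∎

## Appendix A Properties of the reference system

**Lemma A.1.** *Under Assumption 2.1, $p$ is smooth on $|\nu-\nu_c|<s_0$. There are vertices $\kappa_n$, with moments of all orders and with $\bar\kappa_n=p_n$, such that*
$$
\mathcal T(\psi)=\sum_{n=1}^8\frac1{n!}\sum_{x\in\mathbb Z^3/N\mathbb Z^3}\int\prod_i\psi(x+y_i)\,\kappa_n(dy) \tag{A.1}
$$
*satisfies, for measurable $\psi$ with $|\psi|\le s_0$,*
$$
\big|\mathcal F_N(\nu_c+\psi)-\mathcal F_N(\nu_c)-\mathcal T(\psi)\big|\lesssim\int|\psi|^9d\mathfrak m+e^{-cN}.
$$

*Proof.* The $n$-point correlation function with respect to $\mathfrak m$ is
$$
e^{-\sum_{i<j}v(x_i,x_j)}\ \mathbb E\prod_i\exp\Big(\nu_c+\psi(x_i)-\sum_{y\in\omega}v(x_i,y)\Big).
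$$
Each factor in the expectation is bounded and local.

Suppose the points have a large diameter $D$. Among the cubes $Q$ centred at $x_1$ with sides $8^{-j}D$, $1\le j\le n$, there is one such that $3Q\setminus\frac12Q$ contains none of the points. By Assumption 2.1, the correlation functions factorise between the points inside and outside $Q$, up to $O(e^{-c_nD})$. So the truncated correlation functions are $O(e^{-c_nD})$, uniformly in $N$ and $\psi$.

The $n$-th derivative of $\mathcal F_N$ in the direction $\psi$ is a finite sum of integrals of truncated correlation functions against products of $n$ factors $\psi$. By Hölder's inequality it is $\lesssim\int|\psi|^nd\mathfrak m$. This bounds the Taylor remainder. It also shows that $N^{-3}\mathcal F_N(\nu)$ converges with all its derivatives.

At $\psi=0$, Assumption 2.1 shows that the correlation functions at points of diameter at most $N/8$ converge to periodic limits at the rate $e^{-cN}$. We define $\kappa_n$ by restricting the limiting $n$-th cumulant measure to $y_1\in[0,1)^3$ and symmetrising. ∎

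The next lemma is the local density approximation. It needs no mixing where the field is large.

**Lemma A.2.** *For all $M,\delta>0$ there is $\ell$ with the following property. If $N\ge\ell$, $|\psi|\le M$ and $\psi$ has Lipschitz constant at most $1/\ell$, then*
$$
\Big|\mathcal T(\psi)-\mathcal F_N(\nu_c+\psi)+\mathcal F_N(\nu_c)-\int(U-U_8)(\psi)\,dx\Big|\le\delta\int\psi^8\,(d\mathfrak m+dx)+O(e^{-cN}).
$$

*Proof.* Let $\Theta(\psi)$ be the expression inside the absolute value. By Lemma A.1 there is $s_1>0$ such that the bound holds, with $\delta/2$ in place of $\delta$, for all measurable $\psi$ with $|\psi|\le s_1$.

Partition $\mathbb T_N$ into boxes with integer corners and sides in $[\ell_0,2\ell_0]$. Let $D$ be the union of the boxes in which $|\psi|$ exceeds $s_1$ somewhere. For large $\ell$ we have $|\psi|\ge s_1/2$ on $D$, so $|D|\le(2/s_1)^8\int\psi^8dx$. It therefore suffices to prove
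$$
\Theta(\psi)-\Theta(\psi\mathbf 1_{D^c})=o(1)\,|D|,
$$
where $o(1)$ refers to $\ell\to\infty$ followed by $\ell_0\to\infty$.

Adding a particle lowers the energy by a bounded amount. So forbidding particles within distance $d_1$ of the boundaries of the boxes in $D$ changes $\mathcal F_N$ by $O(|D|/\ell_0)$. After this change, the partition function factorises over these boxes and $D^c$, and the factor of $D^c$ is the same for both fields.

In each box $Q\subset D$ we may replace $\psi$ by a constant $s$, at a cost $O(|Q|\ell_0/\ell)$. The logarithm of the corresponding factor is then $|Q|(p(\nu_c+s)+o(1))$, uniformly in $|s|\le M$. Hence
$$
\mathcal F_N(\nu_c+\psi)-\mathcal F_N(\nu_c+\psi\mathbf 1_{D^c})=\int_D\big(p(\nu_c+\psi)-p_0\big)\,dx+o(1)|D| .
$$

In $\mathcal T(\psi)-\mathcal T(\psi\mathbf 1_{D^c})$, only terms with a point in $D$ contribute. Those for which $x$ and the points $x+y_i$ do not all lie in one box have total weight $O(|D|/\ell_0)$. The others sum to $\int_D\sum_{n=1}^8p_n\psi^n/n!\,dx+o(1)|D|$. Subtracting the two identities proves the claim. ∎

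The last lemma rests on the Bochner-type argument of [BCDP06, KKO13]. Mixing properties of this kind are derived from a spectral gap in [GJM+26]. We include the short proof of the case we need.

**Lemma A.3.** *Hard spheres satisfy Assumption 2.1 if $e^{\nu_c}\mathfrak v<11$.*

*Proof.* A boundary condition sets the activity to zero on some set. So consider compactly supported activities $0\le z(x)\le11/\mathfrak v$.

Let $\mathcal L$ generate the reversible dynamics in which particles die at rate $1$ and are born at rate $\beta_x=z(x)\mathbf 1_{\operatorname{dist}(x,\omega)\ge d_0}$. Put $D_xf=f(\omega\cup\{x\})-f(\omega)$. Applying the Georgii–Nguyen–Zessin identity twice gives
$$
\mathbb E(\mathcal Lf)^2=\mathbb E\!\int\!\beta_x(D_xf)^2+\mathbb E\!\iint_{|x-y|<d_0}\!\beta_x\beta_y\,D_xf\,D_yf+\mathbb E\!\iint_{|x-y|\ge d_0}\!\beta_x\beta_y(D_xD_yf)^2 .
$$
The Fourier transform of $\mathbf 1_{|x|<d_0}$ is $3\mathfrak v(\sin s-s\cos s)/s^3\ge-0.087\,\mathfrak v$, where $s=d_0|k|$. So the right-hand side is at least $1-0.087\cdot11>0.04$ times the Dirichlet form $\mathbb E\int\beta_x(D_xf)^2$. Thus the spectral gap is at least $0.04$.

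Let $|f|\le1$ depend on the configuration in $Q$. Let $f_x=\mathbf 1_{\operatorname{dist}(x,\omega)\ge d_0}$, with $x$ within distance $d_0$ of $\partial(2Q)$. Information travels only along chains of attempted births at successive distances below $d_0$. Counting these chains gives
$$
\big|e^{t\mathcal L}(ff_x)-e^{t\mathcal L}f\cdot e^{t\mathcal L}f_x\big|\lesssim\ell^3e^{O(t)-\ell}.
$$
Taking $t$ to be a small multiple of $\ell$ and using the gap, we obtain $|\operatorname{Cov}(f,f_x)|\lesssim e^{-c\ell}$.

Finally, interpolate linearly between the activities $z_0$ and $z_1$ given by two boundary conditions. Along the interpolation, the derivative of $\mathbb Ef$ is $\int(z_1-z_0)(x)\operatorname{Cov}(f,f_x)\,dx$, which is exponentially small in $\ell$. ∎
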